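\documentclass[11pt]{amsart}
\usepackage{amsfonts,amsmath,amssymb,amsthm,enumerate}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{eg}[thm]{Example}
\newtheorem{ques}[thm]{Question}
\newtheorem{chunk}[thm]{\hspace*{-1.065ex}\bf}
\numberwithin{equation}{thm}

\newcommand{\fm}{\mathfrak m}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fq}{\mathfrak q}
\newcommand{\fP}{\mathfrak P}
\newcommand{\cB}{\mathcal B}
\newcommand{\cK}{\mathcal K}
\newcommand{\cN}{\mathcal N}
\newcommand{\cT}{\mathcal T}
\newcommand{\tensor}{\otimes^{\bf L}}
\newcommand{\len}{\lambda}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\depth}{depth}
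\DeclareMathOperator{\cx}{cx}
\DeclareMathOperator{\pd}{pd}
\DeclareMathOperator{\cod}{codim}
\DeclareMathOperator{\Ht}{ht}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\hh}{H}

\begin{document}

\title[Sharp bounds on depth of tensor products]{Sharp bounds on depth of tensor products over complete intersections}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $R$ be a local complete intersection of codimension $c$, and let $M$ and $N$ be finitely generated $R$-modules whose higher Tor modules have finite length. We prove that these Tor modules vanish whenever $\depth(M\otimes_RN)\geq c+1$, with no assumption on the depths of $M$ and $N$. If $R$ contains a field and the pair has complexity less than $c$, then depth $c$ suffices. Both bounds are optimal, the second one already for modules of finite projective dimension. Our examples show that such modules need not be Tor-rigid over complete intersections. They also give a negative answer, over a one-dimensional domain, to a question that stems from work of Huneke, Jorgensen and Wiegand.
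\end{abstract}

\maketitle

\section{Introduction}

We study the following problem, which grew out of the work of Huneke, Jorgensen and Wiegand \cite{HJW}.

\begin{ques}\label{q} (see \cite[1.1]{CST}, \cite[1.1]{CIPW} and \cite[4.4]{ACS2})
Let $M$ and $N$ be finitely generated modules over a local complete intersection $R$ of codimension $c$, and suppose that $M\otimes_RN$ is a $(c+1)$st syzygy. When is the pair $(M,N)$ \emph{Tor-independent}, meaning that $\Tor_i^R(M,N)=0$ for all $i\geq1$? Is it enough that one of the modules has rank, or that $R$ is a domain?
\end{ques}

For $c=0$ Tor-independence is automatic, by Auslander \cite{Au} and Lichtenbaum \cite{Li}. For $c=1$ rank suffices, by Huneke and Wiegand \cite[2.7]{HW1}. The criteria known for arbitrary $c$ impose conditions on the two factors as well as on their tensor product. Dao \cite[\S7]{Da} assumes that $M$ and $N$ satisfy Serre's condition $(S_c)$ and that $M$ is free in codimension at most $c$. His result was extended to the ramified case in \cite{CIPW}, and there are variants due to Matsui \cite{Ma} and to Asgharzadeh, Celikbas and Sadeghi \cite[1.3]{ACS2}.

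The closest result to ours is due to Celikbas, Sadeghi and Takahashi. Suppose that $\Tor_i^R(M,N)$ has finite length for all $i\geq1$. They prove in \cite[1.2]{CST} that, if $\depth(M\otimes_RN)\geq c+1$, then Tor-independence is equivalent to the depth formula (\ref{df}). More precisely \cite[3.1]{CST}, if $\depth(M\otimes_RN)\geq\cx(M,N)+1$, where $\cx$ denotes complexity, then Tor-independence is equivalent to
\[
(*)\qquad\depth(M)+\depth(N)\geq\depth(R)+\cx(M,N).
\]
We show that, under the hypotheses of \cite[1.2]{CST}, these equivalent conditions always hold. Below $\len$ denotes length. Admissibility is defined in (\ref{ci}), and it holds whenever $R$ contains a field.

\begin{thm}\label{A}
Let $R$ be a local complete intersection of codimension $c$, and let $M$ and $N$ be finitely generated $R$-modules with $\len(\Tor_i^R(M,N))<\infty$ for all $i\geq1$. Assume one of the following:
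\begin{enumerate}[\rm(i)]
\item $\depth(M\otimes_RN)\geq c+1$.
\item $\depth(M\otimes_RN)\geq c>\cx(M,N)$, and $R$ is admissible.
\end{enumerate}
Then $(M,N)$ is Tor-independent, and hence it satisfies the depth formula.
\end{thm}

Thus, over admissible rings, $(*)$ is redundant in \cite[3.1]{CST} when $\cx(M,N)\geq c-1$. One might expect it to be redundant in every complexity. This is false: small complexity lowers the required depth by one, and in general by no more.

\begin{thm}\label{B}
Let $k$ be a field and $c$ a positive integer. In each of the following cases there exist a local complete intersection $k$-algebra $R$ of codimension $c$ and a pair $(M,N)$ that is not Tor-independent, has $\len(\Tor_i^R(M,N))<\infty$ for all $i\geq1$, and has the stated properties.
\begin{enumerate}[\rm(i)]
\item For all $k$ and $c$: $\depth(M\otimes_RN)=c$.
\item For $k$ infinite of positive characteristic and $c\geq2$: $\pd(M)=c$, so that $\cx(M,N)=0$, and $\depth(M\otimes_RN)=c-1$.
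\end{enumerate}
In {\rm(ii)} there is also a finitely generated $R$-module $N_0$ with
\[
\Tor_1^R(M,N_0)=\dots=\Tor_{c-1}^R(M,N_0)=0\neq\Tor_c^R(M,N_0).
\]
\end{thm}

Part (i) is a variant of an example of Avramov and Jorgensen \cite[4.1]{Jo}; the new assertion is (ii). Recall that $M$ is \emph{Tor-rigid} if, for each finitely generated $N$, the vanishing of one $\Tor_i^R(M,N)$ with $i\geq1$ forces the vanishing of all later ones. Heitmann \cite{He} found a module of finite projective dimension that is not Tor-rigid, and it has been a long-standing question whether this can happen over a complete intersection \cite[3.1(i)]{CW}. Theorem \ref{B} shows that it happens in codimension two. Among rings containing a field this is the least possible codimension, by \cite[Theorem 3]{Li}. Over such rings $c\geq1$ consecutive vanishing Tors do suffice when $\pd(M)<\infty$ \cite[6.3]{Da}, and Theorem \ref{B} shows that this number is optimal. By Bergh \cite[3.6]{Be}, $N_0$ may be taken to have finite projective dimension too. In Example \ref{explicit} we also give an explicit non-rigid module of projective dimension two, in codimension four, over an arbitrary field.

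We return to Question \ref{q}. Theorem \ref{A} reduces it to primes of small height, and our examples show that rank is not enough.

\begin{cor}\label{C}
In the setting of Question \ref{q}, the pair $(M,N)$ is Tor-independent if and only if $(M_\fp,N_\fp)$ is Tor-independent for every prime $\fp$ of height at most $c$. This holds if $R_\fp$ is regular for all such $\fp$.
\end{cor}

\begin{thm}\label{D}
In every characteristic there are a one-dimensional local complete intersection domain $R$, containing a field, and finitely generated torsion-free $R$-modules $M$ and $N$ such that $M\otimes_RN$ is torsion-free but $(M,N)$ is not Tor-independent. In particular neither $M$ nor $N$ is free.
\end{thm}

Here $M\otimes_RN$ is maximal Cohen--Macaulay, hence a syzygy of every order. So Theorem \ref{D} disproves \cite[Conjecture 1.1]{CIPW} and answers both parts of \cite[Question 4.4]{ACS2}. The Huneke--Wiegand conjecture on $M\otimes_RM^*$ was recently disproved over Gorenstein domains \cite{CGI,Ph}; we make no claim about it over complete intersections.

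\section{Definitions and Preliminary Results}

\begin{chunk}\textbf{Convention.}
Local rings are commutative and Noetherian. The maximal ideal of $R$ is $\fm$, the modules $M$ and $N$ are finitely generated, and $\depth(0)=\infty$. A complex is \emph{finite} if its total homology is finitely generated.
\end{chunk}

\begin{chunk}\label{ci}\textbf{Complete intersections and complexity.}
By a \emph{power series ring} we mean a ring $V[[x_1,\dots,x_m]]$, where $V$ is a field or a complete discrete valuation ring. Every complete regular local ring has the form $Q/(g)$ with $Q$ a power series ring and $g\neq0$.

A local ring $R$ is a complete intersection of codimension $c$ if $\widehat R=Q/(f_1,\dots,f_c)$, where $Q$ is a complete regular local ring and $f_1,\dots,f_c$ is a regular sequence in the square of its maximal ideal. We call $R$ \emph{admissible} if $Q$ can be chosen to be a power series ring. Localizations of $R$ are complete intersections of codimension at most $c$.

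The \emph{complexity} $\cx(M,N)$ is the least $r\geq0$ such that the number of generators of $\Ext^i_R(M,N)$ is $O(i^{r-1})$. It is at most $c$. We use the following result of Avramov and Buchweitz \cite[2.4, 2.5 and 6.1]{AvBu}. If $R=Q/(f_1,\dots,f_c)$ has algebraically closed residue field and $\cx(M,N)<c$, then the $f_j$ can be chosen so that $\Tor_i^{Q/(f_1)}(M,N)=0$ for all $i\gg0$.
\end{chunk}

\begin{chunk}\label{df}\textbf{Depth formula.} (\cite[2.5]{HW1})
Tor-independent modules over a local complete intersection satisfy
\[
\depth(M)+\depth(N)=\depth(R)+\depth(M\otimes_RN).
\]
\end{chunk}

\begin{chunk}\label{lc}\textbf{Local cohomology.}
For a complex $X$ and a prime $\fp$, we write $\hh^j_\fp(X)$ for the $j$th local cohomology of the localization $X_\fp$ at its maximal ideal. If $\len(\Tor^R_i(M,N))<\infty$ for all $i\geq1$, then the truncation triangle for $M\tensor_RN$ gives
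\begin{equation}\label{trunc}
\hh^j_\fm(M\tensor_RN)\cong
\begin{cases}\hh^j_\fm(M\otimes_RN)&\text{if }j\geq0,\\ \Tor^R_{-j}(M,N)&\text{if }j<0.\end{cases}
\end{equation}

Let $X$ be a finite complex over a regular local ring $S$. By local duality, $\hh^j_\fp(X)$ is the Matlis dual of $\Ext_S^{\Ht\fp-j}(X,S)_\fp$. For $\fq\subseteq\fp$ put $r=\Ht\fp-\Ht\fq$. Then:
\begin{enumerate}[\rm(i)]
\item If $\hh^j_\fp(X)=0$, then $\hh^{j-r}_\fq(X)=0$.
\item $\hh^j_\fp(X)$ has finite length if and only if $\hh^{j-r}_\fq(X)=0$ for all $\fq\subsetneq\fp$.
\end{enumerate}
When $\hh^j_\fp(X)$ has finite length for all $j\leq i$, we set
\[
\chi^i_\fp(X)=\sum_{j\leq i}(-1)^{i-j}\len(\hh^j_\fp(X)).
\]
\end{chunk}

\begin{chunk}\textbf{Change of rings.}
Let $R=Q/(g)$ with $g$ a non-zerodivisor, and let $M$ and $N$ be $R$-modules. Put $X=M\tensor_QN$ and $X'=M\tensor_RN$. Tensoring the triangle $M[1]\to M\tensor_QR\to M$ with $N$ over $R$ gives, at each prime $\fp$, an exact sequence
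\begin{equation}\label{les}
\cdots\to\hh^{j+1}_\fp(X')\to\hh^j_\fp(X)\to\hh^j_\fp(X')\to\hh^{j+2}_\fp(X')\to\hh^{j+1}_\fp(X)\to\cdots.
\end{equation}
\end{chunk}

\section{Main result}

We deduce Theorem \ref{A} from a statement that needs no finite length hypothesis.

\begin{thm}\label{main}
Let $R$ be a local complete intersection of codimension $c$, and let $M$ and $N$ be finitely generated $R$-modules. Put $s=c-1$ if $R$ is admissible and $\cx(M,N)<c$, and put $s=c$ otherwise. Suppose that, for some $i\leq0$,
\[
\hh^j_\fm(M\tensor_RN)=0\quad\text{for }j=i,\dots,i+s.
\]
Then $\hh^j_\fm(M\tensor_RN)=0$ for all $j\leq i+s$.
\end{thm}

The outline of the proof is that of the classical rigidity theorems for Tor. We reduce to the diagonal as in \cite{Au}, use partial Euler characteristics as in \cite{Li}, and induct on the codimension as in \cite{Mu}. The difficulty is that local cohomology modules need not be finitely generated, so Nakayama's lemma does not apply. We overcome this by working at all primes at once. For earlier rigidity results on local cohomology of tensor products, under local freeness hypotheses, see \cite[2.4]{HW2} and \cite[1.1]{ACS1}.

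\begin{dfn}
A finite complex $X$ over a regular local ring is \emph{rigid} if the following hold for every prime $\fp$.
\begin{enumerate}[\rm(a)]
\item If $\hh^i_\fp(X)=0$ for some $i\leq0$, then $\hh^j_\fp(X)=0$ for all $j\leq i$.
\item If $i\leq-1$, and the modules $\hh^j_\fp(X)$ with $j\leq i$ have finite length and are not all zero, then $\chi^i_\fp(X)>0$.
\end{enumerate}
\end{dfn}

\begin{lem}\label{koszul}
Let $X$ be a rigid complex over a regular local ring $S$, and let $y\in S$. Then the cone $X'$ of $y\colon X\to X$ is rigid.
\end{lem}

\begin{proof}
Fix a prime $\fp$. We may assume that $y\in\fp$ and that $\fp$ is the maximal ideal. There are exact sequences
\begin{equation}\label{cone}
0\to\hh^j_\fp(X)/y\hh^j_\fp(X)\to\hh^j_\fp(X')\to(0:_{\hh^{j+1}_\fp(X)}y)\to0.
\end{equation}

(a) Suppose $\hh^i_\fp(X')=0$ with $i\leq0$. Each element of $\hh^{i+1}_\fp(X)$ is killed by a power of $y$, so this module is zero. Let $\fq\subsetneq\fp$ and $r=\dim S/\fq$. By (\ref{lc})(i) we have $\hh^{i+1-r}_\fq(X)=0$. As $i+1-r\leq0$, rigidity of $X$ gives $\hh^{i-r}_\fq(X)=0$. Hence $\hh^i_\fp(X)$ has finite length by (\ref{lc})(ii), and it is zero by (\ref{cone}) and Nakayama's lemma. Therefore $\hh^j_\fp(X)=0$ for all $j\leq i+1$, and $\hh^j_\fp(X')=0$ for all $j\leq i$.

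(b) Suppose $i\leq-1$ and $\hh^j_\fp(X')$ has finite length for all $j\leq i$. Put $D_j=\Ext_S^{\dim S-j}(X,S)$. By (\ref{cone}), $D_j/yD_j$ has finite length for $j\leq i+1$, and
\[
\len(\hh^j_\fp(X'))=\len(0:_{D_j}y)+\len(D_{j+1}/yD_{j+1})\quad\text{for }j\leq i.
\]
Let $\Sigma$ be the set of primes $\fq$ with $\dim S/\fq=1$ and $y\notin\fq$. For $j\leq i+1$ the support of $D_j$ lies in $\Sigma\cup\{\fp\}$. The associativity formula for multiplicities and local duality give
\[
\len(D_j/yD_j)-\len(0:_{D_j}y)=\sum_{\fq\in\Sigma}\len(S/(\fq,y))\,\len(\hh^{j-1}_\fq(X)).
\]
Taking alternating sums, we obtain
\[
\chi^i_\fp(X')=\len(0:_{D_{i+1}}y)+\sum_{\fq\in\Sigma}\len(S/(\fq,y))\,\chi^i_\fq(X).
\]
All terms on the right are nonnegative, since $X$ is rigid. Suppose they are all zero. Then $\hh^i_\fq(X)=0$ for $\fq\in\Sigma$, so $D_{i+1}$ has finite length. As $y$ is injective on it, $D_{i+1}=0$. Since $i+1\leq0$, condition (a) for $X$ gives $\hh^j_\fp(X)=0$ for all $j\leq i+1$. Thus $\hh^j_\fp(X')=0$ for all $j\leq i$.
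\end{proof}

\begin{lem}\label{regular}
If $M$ and $N$ are finitely generated modules over a power series ring $Q$, then $M\tensor_QN$ is rigid.
\end{lem}

\begin{proof}
Write $Q=V[[x]]$ and $S=V[[x,x']]$, where $x'$ is a second copy of the variables $x$. Extend $M$ to $S$ along $x\mapsto x$, and $N$ along $x\mapsto x'$. Let $L(M,N)$ be the derived tensor product of the two extensions. Then $M\tensor_QN$ is the Koszul complex of $L(M,N)$ on the sequence $x-x'$. By Lemma \ref{koszul} it suffices to prove that $L=L(M,N)$ is rigid over $S$.

The extension of a $V$-flat module $N$ is flat over $V[[x]]$, by the local criterion for flatness. A first syzygy of any $N$ is $V$-flat, so $L$ has homology only in homological degrees $0$ and $1$. Hence $\hh^j_\fP(L)=0$ for all $j\leq-2$ and all primes $\fP$ of $S$. It remains to prove that $\hh^{-1}_\fP(L)\neq0$ implies $\hh^0_\fP(L)\neq0$.

Let $\fp$ and $\fq$ be the two contractions of $\fP$ to $Q$, and put $\epsilon(\fP)=\Ht\fP-\Ht\fp-\Ht\fq$. If $L_\fP$ is not acyclic, it is represented by a minimal free complex of length $\pd(M_\fp)+\pd(N_\fq)$. Local duality and the Auslander--Buchsbaum formula therefore give
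\begin{equation}\label{eps}
\inf\{j\mid\hh^j_\fP(L)\neq0\}=\epsilon(\fP)+\depth(M_\fp)+\depth(N_\fq).
\end{equation}
Applying this to $L(Q/\fp,Q/\fq)$ shows that $\epsilon(\fP)\geq-1$ for every $\fP$.

Now assume $\hh^{-1}_\fP(L)\neq0$. Then $\epsilon(\fP)=-1$, and $M_\fp$ and $N_\fq$ have depth zero. Put $M'=\Gamma_\fp(M)$ and $N'=\Gamma_\fq(N)$. By (\ref{eps}), $\hh^{-1}_\fP$ vanishes on $L(M/M',N)$ and on $L(M',N/N')$. So there are injections
\[
\hh^0_\fP(L(M',N'))\hookrightarrow\hh^0_\fP(L(M',N))\hookrightarrow\hh^0_\fP(L).
\]
A prime $\fP'\subseteq\fP$ in the support of $L(M',N')$ also contracts to $\fp$ and $\fq$. Since $\epsilon(\fP')\geq-1=\epsilon(\fP)$, it equals $\fP$. Thus $L(M',N')_\fP$ has homology of finite length, and its zeroth local cohomology is its zeroth homology. This is nonzero because $M'_\fp\neq0\neq N'_\fq$.
\end{proof}

\begin{lem}\label{hyp}
Let $Q$ be a power series ring and $R=Q/(g)$ with $g\neq0$. If $\Tor^R_j(M,N)=0$ for all $j\gg0$, then $X'=M\tensor_RN$ satisfies condition {\rm(a)} at every prime of $Q$.
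\end{lem}

\begin{proof}
The complex $X'$ is finite over $Q$. We argue by induction on $\Ht\fp$. Suppose $\hh^i_\fp(X')=0$ with $i\leq0$. By (\ref{lc}) and the induction hypothesis, $h^j=\len(\hh^j_\fp(X'))$ is finite for all $j\leq i$. Put $X=M\tensor_QN$. From (\ref{les}) we get an injection $\hh^{i-1}_\fp(X)\hookrightarrow\hh^{i-1}_\fp(X')$ and a finite exact sequence ending in
\[
\cdots\to\hh^{i-1}_\fp(X')\to\hh^{i-2}_\fp(X)\to\hh^{i-2}_\fp(X')\to0.
\]
Counting lengths gives $\chi^{i-2}_\fp(X)=\sum_{j\leq i-2}(-1)^{i-j}(h^{j+1}+h^j)=h^{i-1}$. Hence
\[
\chi^{i-1}_\fp(X)=\len(\hh^{i-1}_\fp(X))-h^{i-1}\leq0.
\]
By Lemma \ref{regular}, $\hh^j_\fp(X)=0$ for all $j\leq i-1$. So $h^{i-1}=0$, and (\ref{les}) gives $h^j\leq h^{j+2}$ for $j\leq i-2$. Therefore $h^j=0$ for all $j\leq i$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
We may complete $R$ and, when $s=c-1$, make its residue field algebraically closed. By (\ref{ci}), $R$ is then the quotient of a ring $R_0=Q/(g)$ by a regular sequence of length $s$, where $Q$ is a power series ring and $\Tor^{R_0}_j(M,N)=0$ for $j\gg0$. We prove the assertion for all such presentations by induction on $s$. The case $s=0$ is Lemma \ref{hyp}.

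For $s\geq1$ write $R=R'/(f)$, where $R'$ has such a presentation of length $s-1$. By (\ref{les}), $\hh^j_\fm(M\tensor_{R'}N)$ vanishes for $i\leq j\leq i+s-1$. By induction it vanishes for all $j\leq i+s-1$. For these $j$ the map $\hh^j_\fm(M\tensor_RN)\to\hh^{j+2}_\fm(M\tensor_RN)$ is therefore injective. Since $\hh^j_\fm(M\tensor_RN)=0$ for $j=i+s$ and $j=i+s-1$, the result follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
In both cases $\depth(M\otimes_RN)\geq s+1$. Apply Theorem \ref{main} with $i=0$, and use (\ref{trunc}) and (\ref{df}).
\end{proof}

\section{Sharpness of the bounds}

In this section we prove Theorem \ref{B}. Part (i) is quickly settled; cf.\ \cite[4.1]{Jo}.

\begin{eg}\label{easy}
Let $R=k[[x_1,\dots,x_c,y_1,\dots,y_c]]/(x_1y_1,\dots,x_cy_c)$. Put $M=R/(y_1\cdots y_c)$ and $N=R/(y_1,\dots,y_c)$. Then $M\otimes_RN=N$ has depth $c$. The ideal $(y_1\cdots y_c)$ is isomorphic to $R/(x_1,\dots,x_c)$, so
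\[
\Tor_i^R(M,N)\cong\Tor_{i-1}^R(R/(x_1,\dots,x_c),N)\quad\text{for }i\geq1.
\]
These modules are killed by $\fm$, and the first one is $k$.
\end{eg}

For part (ii) we use Auslander's transpose \cite{AuBr} to pass from Ext to Tor.

\begin{lem}\label{transpose}
Let $R$ be a Cohen--Macaulay local ring with $\dim R\geq2m-1$, where $m\geq2$. Let $W$ be a finitely generated module of grade at least $m$. Let $Y$ be a complex whose cohomology has finite length and lies in degrees $0,\dots,m-1$. Assume that
\[
\Ext^0_R(W,Y)\neq0\quad\text{and}\quad\Ext^i_R(W,Y)=0\text{ for }1\leq i\leq m-1.
\]
Then there are finitely generated modules $M$, $N_0$ and $N$ such that:
\begin{enumerate}[\rm(i)]
\item $\pd(M)=m$, and $N_0$ and $N$ are locally free on the punctured spectrum.
\item $\Tor_i^R(M,N_0)=0$ for $1\leq i\leq m-1$, and $\Tor_m^R(M,N_0)\neq0$.
\item $\Tor_1^R(M,N)\neq0$ and $\depth(M\otimes_RN)\geq m-1$.
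\end{enumerate}
\end{lem}

\begin{proof}
Let $G$ be a resolution of $Y$ by finitely generated free modules, indexed homologically, with $G_i=0$ for $i\leq-m$. Put $N_0=\coker(G_1\to G_0)$. It is resolved by $G_{\geq0}$, and it is locally free on the punctured spectrum because $G$ is split exact there. The grade assumption gives $\Ext^j_R(W,G_{<0})=0$ for $j\leq m$. Hence $\Ext^j_R(W,N_0)\cong\Ext^j_R(W,Y)$ for $j\leq m-1$.

Let $F$ be a minimal free resolution of $W$, and put $M=\coker(F_{m-1}^*\to F_m^*)$. By the grade assumption, $0\to F_0^*\to\dots\to F_m^*$ resolves $M$. So $\Tor_i^R(M,N_0)\cong\Ext_R^{m-i}(W,N_0)$ for $1\leq i\leq m$, which proves (ii).

Put $N=\coker(G_m\to G_{m-1})$. Then $\Tor_1^R(M,N)\cong\Tor_m^R(M,N_0)$. By (ii), the sequence
\[
0\to M\otimes_RN\to M\otimes_RG_{m-2}\to\dots\to M\otimes_RG_0\to M\otimes_RN_0\to0
\]
is exact. As $\depth(M)=\dim R-m\geq m-1$, the depth lemma gives (iii).
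\end{proof}

\begin{chunk}\label{ring}\textbf{The rings.}
Fix a field $k$ and integers $n>c\geq2$. With indeterminates $a_{ij}$, for $1\leq i\leq n$ and $1\leq j\leq c$, put
\[
P=k[x_1,\dots,x_n],\qquad f_j=\sum_{i=1}^nx_ia_{ij},\qquad A=P[a_{ij}]/(f_1,\dots,f_c),
\]
and let $W=A/(x_1,\dots,x_n)=k[a_{ij}]$. The $f_j$ form a regular sequence, as one sees by setting $a_{ij}=0$ for $i\neq j$. Let $R$ be the localization of $A$ at the ideal generated by all the variables; we also write $W$ for $W\otimes_AR$. Then $R$ is a complete intersection of codimension $c$ and dimension $nc+n-c$, and $W$ has grade $n-c$.
\end{chunk}

\begin{prop}\label{construct}
In the setting of {\rm(\ref{ring})}, let $k$ be infinite of characteristic $p>0$. There is a complex $C$ of finitely generated free $A$-modules, zero in negative degrees, such that:
\begin{enumerate}[\rm(i)]
\item $\hh(C)$ is finite-dimensional over $k$, and $\hh_i(C)=0$ for $i\geq c$.
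\item $\hh_0(W\otimes_AC)$ is nonzero and is killed by all the variables.
\item $\hh_i(W\otimes_AC)=0$ for $1\leq i\leq c-1$.
\end{enumerate}
\end{prop}

The idea is to start from a $P$-complex $F$ with finite length homology such that $F\otimes_Pk$ looks, in low degrees, like a free module over an exterior algebra on $c$ generators. We then deform a direct sum of copies of $F$ into an $A$-complex on which the homotopies for the $f_j$ induce this exterior action. The deformation is found by standard Maurer--Cartan obstruction theory, and it is a variant of a system of higher homotopies in the sense of \cite[\S7]{Ei}.

\begin{proof}
\emph{Step 1: a complex over $P$.}
Let $\Lambda$ be the exterior $k$-algebra on $z_1,\dots,z_c$. We construct a minimal graded complex $F$ of free $P$-modules with
\[
F_i=P(-D_i)\otimes_k(\Lambda^i)^{\oplus n}\quad\text{for }0\leq i\leq c-1.
\]
Put $D_0=0$. Suppose that $i\leq c-1$, and that $F_i\to\dots\to F_0$ has been constructed with homology of finite length in degrees less than $i$. Let $Z$ be the kernel at $F_i$; for $i=0$ this is $F_0$. It defines a vector bundle of rank $n\binom{c-1}{i}$ on $\mathbb P^{n-1}$. Choose $D_{i+1}\geq D_i+n$ so large that $Z$ is generated in degrees at most $D_{i+1}$, and that $\hh_0,\dots,\hh_{i-1}$ vanish in degrees at least $D_{i+1}$.

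A globally generated bundle of rank $r$ on $\mathbb P^{n-1}$ is generated by $r+n-1$ general sections. If $i\leq c-2$, then $n\binom c{i+1}\geq n\binom{c-1}i+n$. So a general graded map $F_{i+1}\to Z$ has cokernel of finite length, and we take it as the next differential. If $i=c-1$, we finish $F$ with the minimal graded free resolution of $Z_{\geq D_c}$.

The complex $F$ is bounded, its homology has finite length, and $\hh_i(F)=0$ for $i\geq c$. By construction, $\Hom_P(F_l,\hh_i(F))$ vanishes in nonnegative internal degrees whenever $l\geq i+2$. Hence, for $r\geq2$, the module $\hh^r(\End_PF)$ vanishes in nonnegative internal degrees.

For $q\geq2$, let $F^{[q]}$ be obtained from $F$ by the flat substitution $x_i\mapsto x_i^q$, the degrees of the basis elements being multiplied by $q$. Put $E=\End_P(F^{[q]})$, with its basis of elementary matrices. The ring $P$ has a basis over $k[x_1^q,\dots,x_n^q]$ in degrees at most $n(q-1)$. So there is an integer $\tau\geq1$, independent of $q$, for which the following hold.
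\begin{enumerate}[\rm(E1)]
\item The degrees of the basis elements of $E$ are multiples of $q$, and are at most $q\tau$.
\item $\hh(E)$ vanishes in internal degrees at least $q\tau$.
\item For $r\geq2$, $\hh^r(E)$ vanishes in internal degrees at least $q(n-1)$.
\end{enumerate}
Let $z_j$ act $P$-linearly on $F^{[q]}_i$ by exterior multiplication for $i\leq c-2$, and by zero for $i\geq c-1$. These elements of $E$ anticommute and have square zero. They are $k$-linear combinations of basis elements of degree at least $qn$.

\smallskip
\emph{Step 2: a DG algebra.}
Let $\cK$ be the DG $P$-algebra with exterior generators $\xi_{ij}$ of cohomological degree $1$, polynomial generators $\eta_j$ of cohomological degree $2$, and differential $d\xi_{ij}=x_i\eta_j$, $d\eta_j=0$. Take divided power variables $t_{ilj}$ of cohomological degree $0$, for $1\leq i<l\leq n$ and $1\leq j\leq c$. Fix a power $p^e>\tau$, and let $U$ be the $k$-span of the divided monomials all of whose exponents are less than $p^e$. Because $k$ has characteristic $p$, this finite-dimensional space is a subalgebra. Make $\cB=\cK\otimes_kU$ into a DG $\cK$-algebra by setting
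\[
d\,t_{ilj}^{(m)}=t_{ilj}^{(m-1)}(x_i\xi_{lj}-x_l\xi_{ij}).
\]

The differential preserves two further gradings. The \emph{order} is the total degree in $t$, $\xi$ and $\eta$. The \emph{weight} assigns $1,2,1,0$ to $x,t,\xi,\eta$, respectively. The part $\cB_s$ of order $s$ is a bounded complex of finitely generated free $P$-modules, generated in weights at most $2s$.

We claim that $\hh^{>0}(\cB_s)$ has finite length for $s\leq\tau$. In these orders the restriction on exponents has no effect, so we may ignore it. By symmetry it suffices to invert $x_1$. Replace $\xi_{lj}$, for $l\geq2$, by $dt_{1lj}$. Replace $t_{ilj}$, for $i\geq2$, by the cycle $x_1t_{ilj}-x_it_{1lj}+x_lt_{1ij}$. The algebra becomes the tensor product of a divided power algebra on these cycles with the algebras on the pairs $(t_{1lj},dt_{1lj})$ and $(\xi_{1j},x_1\eta_j)$. The latter have cohomology only in order zero, and the claim follows.

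Put $Z_s=\hh^0(\cB_s)$. Now fix $q>2\tau$ so large that, for $1\leq s\leq\tau$:
\begin{enumerate}[\rm(B1)]
\item $\hh^{>0}(\cB_s)$ vanishes in weights at least $q$.
\item Every term of the minimal graded free resolution of $Z_s$ is generated in weights at most $q$.
\end{enumerate}

\smallskip
\emph{Step 3: the deformation.}
Consider the DG algebra $\cB\otimes_PE$, with differential $\delta$. Its internal degree is the weight plus the internal degree in $E$. For $s\geq1$, let $J_s$ be the $k$-span of the elements $\omega\otimes g$ such that $g$ is a basis element of $E$, $\omega\in\cB_s$ is homogeneous of positive weight, and $\omega\otimes g$ has internal degree $qm$ for some integer $m\geq ns$. Put $\zeta=\sum_j\eta_j\otimes z_j$, an element of cohomological degree $1$. Each $J_s$ is a subcomplex, and
\[
J_sJ_{s'}\subseteq J_{s+s'},\qquad\zeta J_s+J_s\zeta\subseteq J_{s+1},\qquad\delta\zeta\in J_1,\qquad\zeta^2=0.
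\]

By (E1), the weight of such an $\omega$ is a positive multiple of $q$ and is at least $q(ns-\tau)$. The first fact for $s\leq\tau$, and the second for $s>\tau$, show that this weight exceeds $2s$. Hence
\begin{equation}\label{deep}
J_s\subseteq(x_1,\dots,x_n)(\cB\otimes_PE).
\end{equation}

We claim that $\hh^2(J_s)=0$. Fix an internal degree $qm$ with $m\geq ns$. If $s>\tau$, then $J_s$ coincides with $\cB_s\otimes_PE$ in this degree. That complex is filtered by components of $E$ of internal degree at least $qns-2s>q\tau$, so it is acyclic by (E2).

If $s\leq\tau$, note that $Z_s$ lives in positive weights. So, in degree $qm$, the complex $Z_s\otimes_PE$ is contained in $J_s$. Filter both by the cohomological degree in $E$. Only weights at least $q$ occur, so the inclusion is a quasi-isomorphism by (B1). Now replace $Z_s$ by its minimal free resolution. By (B2), the part of $\hh^2(Z_s\otimes_PE)$ in degree $qm$ is filtered by subquotients of sums of components of the $\hh^r(E)$, $r\geq2$, of internal degree at least $qm-q\geq q(n-1)$. These vanish by (E3), which proves the claim.

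We now choose elements $\Theta_s$ of cohomological degree $1$, with $\Theta_1\in\zeta+J_1$ and $\Theta_s\in J_s$ for $s\geq2$, such that
\[
\delta\Theta_s=-\sum_{0<i<s}\Theta_i\Theta_{s-i}.
\]
For $s=1$ this is possible because $\delta\zeta$ is a $2$-cocycle of $J_1$. For $s\geq2$ the right side lies in $J_s$, since $\zeta^2=0$, and it is a $2$-cocycle by the previous equations and associativity. So the claim applies again. As $U$ is finite-dimensional and $E$ is bounded, $\Theta_s=0$ for $s\gg0$ for degree reasons.

The sum $\Theta=\sum_s\Theta_s$ satisfies $\delta\Theta+\Theta^2=0$. Adding $\Theta$ to the differential of $\cB\otimes_PF^{[q]}$ therefore gives a DG $\cB$-module $\cN$. As a graded $\cK$-module, $\cN$ is free of finite rank.

\smallskip
\emph{Step 4: the complex over $A$.}
Let $\cT=A\langle e_{ij},y_j\rangle$, with exterior variables $e_{ij}$ and divided power variables $y_j$ of homological degrees $1$ and $2$, and with
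\[
\partial e_{ij}=a_{ij},\qquad\partial y_j=\sum_ix_ie_{ij}.
\]
By Tate \cite[Theorem 4]{Ta}, $\cT$ is a free resolution of $A/(a_{ij})=P$. Let $\xi_{ij}$ and $\eta_j$ act on $\cT$ as the partial derivatives with respect to $e_{ij}$ and $y_j$. Then $[\partial,\xi_{ij}]=x_i\eta_j$ and $[\partial,\eta_j]=0$, so $\cT$ is a DG $\cK$-module. Put
\[
C=\cT\otimes_\cK\cN.
\]
Its underlying graded module is $\cT\otimes_P(U\otimes_kF^{[q]})$. So $C$ is a complex of finitely generated free $A$-modules in nonnegative homological degrees.

To prove (i), put $G=\cN/(\xi,\eta)\cN$, a bounded complex of free $P$-modules. The order in $U$ gives a finite filtration of $G$ whose quotients are finite direct sums of copies of $F^{[q]}$. Hence $\hh(G)$ is finite-dimensional and vanishes in degrees at least $c$. Next grade $\cT=\bigoplus_s\cT^{(s)}$ by the total degree in $a$, $e$ and $y$. Then $\cT^{(0)}=P$, the complex $\cT^{(s)}$ is acyclic for $s>0$, and $\xi$ and $\eta$ lower $s$ by one. The subcomplexes $\cT^{(\leq s)}\otimes_\cK\cN$ exhaust $C$, and their successive quotients are $\cT^{(s)}\otimes_PG$. It follows that $\hh(C)\cong\hh(G)$ as $P$-modules.

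To prove (ii) and (iii), reduce modulo $x_1,\dots,x_n$. The differentials of $\cB$ and $F^{[q]}$ become zero, and $\Theta$ becomes $\zeta$ by (\ref{deep}). With $\overline F=F^{[q]}\otimes_Pk$, we obtain
\[
W\otimes_AC\cong W\langle e_{ij}\rangle\otimes_kU\otimes_k\Big(k\langle y_j\rangle\otimes_k\overline F,\ \sum_j\eta_j\otimes z_j\Big).
\]
The first factor is the Koszul resolution of $k$ over $W$. The homology of the last factor in degrees at most $c-1$ depends only on $\overline F_0,\dots,\overline F_{c-1}$ and the maps $z_j$ between them. It is therefore unchanged if $\overline F$ is replaced by $\Lambda^{\oplus n}$. Finally, $k\langle y_j\rangle\otimes_k\Lambda$ is the standard resolution of $k$ over $\Lambda$. So this homology is $k^n$, concentrated in degree $0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{B}]
Part (i) is Example \ref{easy}. For (ii), take $n=2c$ in (\ref{ring}), so that $W$ has grade $c$. Let $Y$ be the Matlis dual of $C\otimes_AR$, with $C$ as in Proposition \ref{construct}. Then $\Ext^i_R(W,Y)$ is the Matlis dual of $\hh_i(W\otimes_AC)\otimes_AR$, so Lemma \ref{transpose} applies with $m=c$. It yields $M$, $N_0$ and $N$ with all the required properties, except that it only gives $\depth(M\otimes_RN)\geq c-1$. Equality holds by Theorem \ref{A}(ii).
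\end{proof}

\section{Applications and Examples}

We first remove the finite length hypothesis from Theorem \ref{A}(i).

\begin{cor}\label{local}
Let $R$ be a local complete intersection of codimension $c$, and let $M$ and $N$ be finitely generated $R$-modules. If $\fp$ is a minimal element of $\bigcup_{i\geq1}\Supp\Tor_i^R(M,N)$, then
\[
\depth_{R_\fp}(M\otimes_RN)_\fp\leq\cod(R_\fp)\leq c.
\]
\end{cor}

\begin{proof}
Over $R_\fp$ the higher Tor modules have finite length and are not all zero. Apply Theorem \ref{A}(i).
\end{proof}

\begin{proof}[Proof of Corollary \ref{C}]
Suppose $(M,N)$ is not Tor-independent, and choose $\fp$ as in Corollary \ref{local}. Since $M\otimes_RN$ is a $(c+1)$st syzygy, its depth at $\fp$ is at least $\min\{c+1,\Ht\fp\}$. Hence $\Ht\fp\leq\cod(R_\fp)\leq c$, which proves the first assertion. If $R_\fp$ were regular, this inequality would make it a field, and that is impossible.
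\end{proof}

The next example is independent of Proposition \ref{construct} and works over every field.

\begin{eg}\label{explicit}
Take $n=6$ and $c=4$ in (\ref{ring}). We construct a nonzero $R$-module $Y$ of finite length with $\Ext^1_R(W,Y)=0$. Lemma \ref{transpose} with $m=2$ then gives a module of projective dimension two that is not Tor-rigid. It also gives a pair of complexity zero, with higher Tor modules of finite length, that is not Tor-independent although its tensor product has positive depth.

The relations on $x_1,\dots,x_6$ over $R$ are generated by the Koszul relations and the four columns of $(a_{ij})$. So, for any $R$-module $Y$, the module $\Ext^1_R(W,Y)$ is the common kernel of the following maps on Koszul cohomology:
\[
\beta_j\colon\hh^1(x;Y)\to\hh^0(x;Y),\qquad(w_i)\mapsto\sum_ia_{ij}w_i\qquad(1\leq j\leq4).
\]

\emph{A building block.} Let $U=(k^2)^{\otimes4}$. Let $h_j$ and $t_j$ act on the $j$th factor by $\left(\begin{smallmatrix}0&1\\0&0\end{smallmatrix}\right)$ and $\left(\begin{smallmatrix}0&0\\1&0\end{smallmatrix}\right)$, respectively. The commutator $\sigma_j=[h_j,t_j]$ is diagonal with entries $\pm1$. In $S=k[u,v]$ write $S_6=E\oplus O$, where $E$ and $O$ have the bases
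\[
e_i=u^{2i}v^{6-2i}\ \ (0\leq i\leq3)\qquad\text{and}\qquad o_i=u^{2i+1}v^{5-2i}\ \ (0\leq i\leq2).
\]
Given linear maps $\phi_1,\dots,\phi_4\colon E\to O$, let $K\subseteq S_6\otimes U$ be the graph of $\phi=\sum_j\phi_j\otimes t_j$. Put $Y_\phi=(S\otimes U)/SK$.

Multiplication $S_1\otimes E\to S_7$ is bijective, and the $t_j$ are commuting nilpotent operators. Hence multiplication $S_1\otimes K\to S_7\otimes U$ is bijective too. Surjectivity shows that $Y_\phi$ vanishes in degrees at least $7$, and injectivity shows that it has no socle below degree $6$. Thus
\[
\hh^0(u,v;Y_\phi)=(S_6\otimes U)/K\cong O\otimes U,\qquad\hh^1(u,v;Y_\phi)\cong K\cong E\otimes U.
\]
The second identification sends a cocycle $(w_1,w_2)$, lifted to $S\otimes U$, to the part of degree $6$ of $vw_1-uw_2$.

The operators $vh_j$ and $-uh_j$ raise degree by one, so they preserve $SK$ and act on $Y_\phi$. They all commute, and $u(vh_j)+v(-uh_j)=0$. The map $(w_1,w_2)\mapsto vh_jw_1-uh_jw_2$ sends $\rho\in K$ to the class of $h_j\rho$. For $w\in E\otimes U$ we have $h_j(w+\phi w)\equiv[h_j,\phi]w$ modulo $K$. So this map is
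\begin{equation}\label{beta}
\phi_j\otimes\sigma_j\colon E\otimes U\to O\otimes U.
\end{equation}

\emph{The module.} Put $o_{-1}=o_3=0$. Define three blocks by the following choices, all unlisted values being zero:
\[
\begin{array}{lll}
Y_1:&\phi_1e_i=o_i,\quad\phi_2e_i=o_{i-1}&(0\leq i\leq3),\\
Y_2:&\phi_3e_i=o_i,\quad\phi_4e_i=o_{i-1}&(0\leq i\leq3),\\
Y_3:&\phi_1e_l=\phi_3e_{l+2}=o_l,\quad\phi_2e_l=\phi_4e_{l+2}=o_{l+1}&(l=0,1).
\end{array}
\]
Let $Y=Y_1\otimes_kY_2\otimes_kY_3$. For $r=1,2,3$, let $x_{2r-1}$, $x_{2r}$, $a_{2r-1,j}$ and $a_{2r,j}$ act on the $r$th factor as $u$, $v$, $vh_j$ and $-uh_j$. This makes $Y$ an $R$-module of finite length.

By the K\"unneth formula, $\hh^1(x;Y)$ is the tensor product of $U^{\otimes3}$ with
\[
(E\otimes O\otimes O)\oplus(O\otimes E\otimes O)\oplus(O\otimes O\otimes E).
\]
On each summand, $\beta_j$ is given by (\ref{beta}) for the corresponding block. Split the third summand according to $E=\langle e_0,e_1\rangle\oplus\langle e_2,e_3\rangle$. Then $\beta_1$ and $\beta_2$ involve only the first summand and the first half of the third, while $\beta_3$ and $\beta_4$ involve only the rest. By symmetry it suffices to treat $\beta_1$ and $\beta_2$.

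Fix a basis vector of $U^{\otimes3}$ and one of the middle factor $O$. An element $\sum b_{il}\,e_i\otimes o_l+\sum b'_{il}\,o_i\otimes e_l$, where $l\leq1$ in the second sum, is killed by $\beta_1$ and $\beta_2$ only if
\[
b_{il}=\pm b'_{il}\quad\text{and}\quad b_{i+1,l}=\pm b'_{i,l-1}\qquad(0\leq i,l\leq2).
\]
Here $b'_{i,-1}=b'_{i,2}=0$. It follows that $b'_{i+1,l}=\pm b'_{i,l-1}$ for $i=0,1$. The cases $l=0$ and $l=2$ give $b'_{10}=b'_{20}=b'_{01}=b'_{11}=0$. The case $l=1$ then gives $b'_{00}=b'_{21}=0$. Hence all the $b_{il}$ vanish as well, and $\Ext^1_R(W,Y)=0$.
\end{eg}

\begin{proof}[Proof of Theorem \ref{D}]
We use generic sections, as in \cite{Ho}. Let $S$ be a Cohen--Macaulay domain, and let $g_1,\dots,g_r$ generate a proper ideal of height $h\geq2$. Then $S'=S[y_1,\dots,y_r]/(\sum g_iy_i)$ is Cohen--Macaulay, and the $g_i$ generate an ideal of height $h-1\geq1$ in it. Inverting any nonzero $g_i$ turns $S'$ into a polynomial ring over $S[1/g_i]$. Hence $S'$ is a domain containing $S$.

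Applying this four times to $P$ shows that the ring $R$ of Example \ref{explicit} is a domain. Let $L$ be the Matlis dual of $Y$, and put $I=(x_1,\dots,x_6)$. Then $L\neq0$ has finite length, $I$ is a nonzero proper ideal, and
\begin{equation}\label{tor1}
\Tor_1^R(R/I,L)=0.
\end{equation}

If $\dim R\geq2$, let $g_1,\dots,g_r$ generate an $\fm$-primary ideal that kills $L$. Put $R(y)=R[y]_{\fm R[y]}$ and $R'=R(y)/(\sum g_iy_i)$. Then $R'$ is a complete intersection domain of dimension $\dim R-1$ that contains $R$. Moreover $L'=L\otimes_RR(y)$ is a nonzero $R'$-module of finite length. The module $\Tor_1^{R'}(R'/IR',L')$ is a quotient of $\Tor_1^{R(y)}(R(y)/IR(y),L')$, which is zero by flatness. Repeating this step, we may assume that $\dim R=1$.

Dualize a surjection $R^m\to I^*$. Since $R$ is Gorenstein and $I$ is maximal Cohen--Macaulay, we obtain an exact sequence $0\to I\to R^m\to M\to0$ with $M$ torsion-free. The inclusion $I\subseteq R$ factors through $I\to R^m$, and $I\otimes_RL\to L$ is injective by (\ref{tor1}). Therefore $\Tor_1^R(M,L)=0$. Choose an exact sequence $0\to N\to R^b\to L\to0$. Then $N$ is torsion-free, and so is $M\otimes_RN$, because it embeds in $M^b$.

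Finally, $\Tor_i^R(M,N)\cong\Tor_{i+1}^R(R/I,L)$ for $i\geq1$. If $(M,N)$ were Tor-independent, then so would be $(R/I,L)$, by (\ref{tor1}). This contradicts the depth formula (\ref{df}), since $R/I$ and $L$ have depth zero and $R$ has depth one.
\end{proof}

Our methods leave two points open. Positive characteristic enters the proof of Proposition \ref{construct} only through the finite-dimensional algebra $U$, but we do not know a substitute for it.

\begin{ques}
Does Theorem \ref{B}(ii) hold over fields of characteristic zero?
\end{ques}

\begin{ques}
Does Theorem \ref{A}(ii) hold when $R$ is not admissible?
\end{ques}

\end{document}
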